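\documentclass[aps,pra,onecolumn,amsmath,amssymb]{revtex4-1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\bP}{\mathbf P}
\begin{document}

\title{Exact Multi-Pole Dark Lumps in Optical Kerr Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shallow holes of light on a continuous wave background imitate, over finite
distances, the lumps of the Kadomtsev-Petviashvili I (KPI) equation. We prove that
the nonintegrable defocusing (2+1)D nonlinear Schr\"odinger equation has multi-pole
dark lumps of its own. For every $N\ge2$ there are exact solutions that split,
without radiation, into $N$ identical lumps with a common limiting velocity. Their
distances grow as the square root of the propagation length, in patterns governed by
Hermite polynomials and their Wronskians. The rates are fixed exactly by the energy
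and momentum of one lump, through two couplings that coincide in KPI theory and
differ at the next order in the depth.
\end{abstract}

\maketitle

\textit{Introduction.--}
A self-defocusing Kerr medium with anomalous dispersion can carry intensity dips
that are localized in both space and time. Shallow disturbances of its background
obey the KPI equation \cite{KT}. Baronio, Wabnitz and Kodama \cite{BWK} used this
reduction to obtain approximate dark lumps of the (2+1)D nonlinear Schr\"odinger
equation (NLSE), and tested them numerically. Their most unusual example is a
multi-pole lump, in which two equal dips scatter anomalously. In KPI such dips never
become free: their distance grows only as the square root of the evolution variable
\cite{GPS,ACTV}. Larger clusters follow the zeros of Wronskians of Hermite
polynomials \cite{YY}.

Rigidly travelling solutions of the NLSE are by now well studied. They were computed
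by Jones and Roberts \cite{JR}, constructed variationally and related to KPI in
Ref.~\cite{BGS}, and built from the KPI lump in Ref.~\cite{LWWY}. Gui, Lai, Qin and
Wei recently obtained them at every subsonic speed \cite{GLQW}. Less is known about
interactions. The KPI limit has been justified on bounded intervals of the slow
variable \cite{CR}, which does not decide whether a multi-pole lump survives
indefinitely. The question is delicate, since the relative velocities tend to zero
and the weak long-range force never becomes negligible. Clusters of this type have
been constructed for one-dimensional nonlocal equations \cite{LanWang,EV} but, to our
knowledge, not for dark lumps.

In this Letter we construct them as exact NLSE solutions, at fixed depth and for any
number of lumps. We first collect the properties of one lump. We then state the
interaction law and the existence theorem, and prove the theorem. Finally we describe
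the patterns, their departure from KPI scattering, and the quantities that an
experiment could measure.

\medskip
\textit{The NLSE in hydrodynamic variables.--}
The envelope obeys
\begin{equation}\label{phys}
iu_z+\tfrac\alpha2u_{tt}+\tfrac\beta2u_{yy}+\gamma|u|^2u=0,\qquad \alpha,\beta>0,\quad\gamma<0 .
\end{equation}
We rescale to $\alpha=\beta=-\gamma=1$ and unit background, so that the sound speed
is $1$. Fix $0<c<1$, and put $\epsilon=\sqrt{1-c^2}$, $x=(t-cz,y)$ and
$u=e^{-iz}\psi(x,z)$. Then
\begin{equation}\label{nls}
i\psi_z-ic\,\partial_1\psi+\tfrac12\Delta\psi+(1-|\psi|^2)\psi=0 .
\end{equation}
This equation is globally well posed for finite-energy data and preserves higher
regularity \cite{Gerard}.

For a field without zeros write $\psi=\sqrt{1+\eta}\,e^{i\theta}$, $U=(\eta,\theta)$
and $Y(U)=(\eta,\nabla\theta,\nabla\eta)$. The momentum is
$\bP=(P_1,P_2)=\int\eta\nabla\theta$. With $E$ the energy, the Hamiltonian of
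Eq.~(\ref{nls}) is
\[
S=E-cP_1=\int s(Y),\qquad
s=\tfrac12(1+\eta)|\nabla\theta|^2+\frac{|\nabla\eta|^2}{8(1+\eta)}+\tfrac12\eta^2-c\,\eta\,\partial_1\theta .
\]
The quadratic part $s_0$ of $s$ is positive definite. For a vector field $b$ let
$P_b(U)=\int\eta\,b\cdot\nabla\theta$ and $X_bU=(\dv(b\eta),b\cdot\nabla\theta)$. With
$\Omega(U,V)=\int(\eta_U\theta_V-\theta_U\eta_V)$, the equation of motion and the
derivative of $P_b$ read
\begin{equation}\label{ham}
\Omega(U_z,V)=S'(U)V,\qquad P_b'(U)V=\Omega(V,X_bU).
\end{equation}
With $(\nabla b)_{ik}=\partial_ib_k$ we also have
\begin{equation}\label{Cb}
Y(X_bU)=b\cdot\nabla Y+C_bY,\qquad
C_bY=\big(\eta\dv b,\ (\nabla b)\nabla\theta,\ (\dv b+\nabla b)\nabla\eta+\eta\nabla\dv b\big).
\end{equation}
Below, $\|\cdot\|$ is the $L^2$ norm, a dot means $d/dz$, and perturbations of $U$ are
written $g=(n,\varphi)$.

\medskip
\textit{Single NLSE dark lump.--}
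Consider a family $Q_c=(\eta_Q,\theta_Q)$ of nonconstant stationary solutions of
Eq.~(\ref{nls}) without zeros. We require that $\eta_Q$ be even in $x_1$ and $x_2$,
that $\theta_Q$ be odd in $x_1$ and even in $x_2$, and that $Y(Q_c)$ be smooth in $c$
with values in every $H^k$. Let $E(c)$ and $P(c)=P_1(Q_c)$ be its energy and momentum.
We call $Q_c$ a \emph{regular lump} if $P'(c)<0$ and, for some $\lambda,C>0$ and all
$g$,
\begin{equation}\label{coer}
S''(Q_c)[g,g]\ge\lambda\|Y(g)\|^2-C|P_1'(Q_c)g|^2-C\Big|\int n\nabla\eta_Q\Big|^2 .
\end{equation}
These are the usual stability conditions. By changing $c$ and rotating, we obtain the
lump $Q^v$ that moves with a small velocity $v$ in the frame of Eq.~(\ref{nls}). Write
$Y^v=Y(Q^v)$ and $\bP(v)=\bP(Q^v)$. Then $M=\partial_v\bP(0)={\rm diag}(P',P/c)$, and
\begin{equation}\label{ker}
S'(Q^v)=P_v'(Q^v),\qquad (S''(Q^v)-P_v'')\nabla Q^v=0,\qquad
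(S''(Q^v)-P_v'')\partial_vQ^v=\bP'(Q^v).
\end{equation}

\smallskip\noindent
\textbf{Proposition.} \emph{(i) For all small $\epsilon>0$ there is a regular lump of
depth $\frac83\epsilon^2+O(\epsilon^4)$. It satisfies
\begin{equation}\label{action}
E-cP=\tfrac{8\pi}9\epsilon^3\big(1+\tfrac13\epsilon^2+O(\epsilon^4)\big),
\end{equation}
and this expansion can be differentiated twice.}

\emph{(ii) Let $\cC_p$ be the class of functions that are $O((1+|x|)^{-p})$ together
with all their derivatives. Every regular lump has $Y^v,\partial_vY^v\in\cC_2$ and
$\nabla Y^v\in\cC_3$, uniformly for small $v$. With $w(x)=x_1+i\epsilon x_2$,
\begin{equation}\label{far}
Y(Q_c)=(c\,\partial_1\vartheta,\nabla\vartheta,0)+O(|x|^{-3}),\qquad
\vartheta=D\RE\frac1{w(x)},\qquad D=-\frac{cE+(1-c^2/2)P}{2\pi\epsilon}.
\end{equation}}

Existence near the KPI lump is known \cite{LWWY}, as are the decay and the dipole
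field \cite{JR,Gravejat}. We give a proof because we also need
Eqs.~(\ref{coer}) and (\ref{action}) and the uniform bounds.

\emph{Proof.} The stationary equations are
\[
(1-\tfrac14\Delta)\eta-c\,\partial_1\theta=\cN_0,\qquad
\Delta\theta-c\,\partial_1\eta=-\dv\cN_1,
\]
where $\cN_0=c\eta\,\partial_1\theta-\eta^2-\frac12|\nabla\psi|^2$ and
$\cN_1=\eta\nabla\theta$. In Fourier variables, with
$d=\frac14|k|^4+\epsilon^2k_1^2+k_2^2$,
\[
\hat\eta=\frac{|k|^2\hat\cN_0-ck_1\,k\cdot\hat\cN_1}{d},\qquad
\widehat{\nabla\theta}=k\,\frac{ck_1\hat\cN_0-(1+|k|^2/4)\,k\cdot\hat\cN_1}{d}.
\]
Together with $\widehat{\nabla\eta}=ik\hat\eta$, this is a fixed point equation
$Y=K_c\,\cN(Y)$ with a bounded multiplier $K_c$.

(i) Put $Y=-2\epsilon^2\tilde Y(X)$ with $X=(2\epsilon x_1,2\epsilon^2x_2)$. If $\xi$
is dual to $X$ and $\kappa=(\xi_1,\epsilon\xi_2)$, then $k=2\epsilon\kappa$ and
$d=4\epsilon^4(|\kappa|^4+|\xi|^2)$. Hence $\epsilon^2K_c$ converges uniformly in
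$\xi$, at rate $\epsilon$, while $\cN/\epsilon^4$ is smooth in $(\epsilon,\tilde Y)$.
At $\epsilon=0$ the equation reduces to $\tilde Y=(\tilde\eta,\tilde\eta,0,0,0)$ and
\[
\tilde\eta=3K_*\tilde\eta^2,\qquad K_*=\xi_1^2/(\xi_1^4+|\xi|^2).
\]
This is solved by the KPI lump $\eta_*=\partial_1\theta_*$,
$\theta_*=4X_1/(|X|^2+3)$. Liu and Wei \cite{LW} proved that the linearized operator
$K_*^{-1}-6\eta_*$ has exactly one negative eigenvalue, and that its decaying kernel
is spanned by $\partial_1\eta_*$ and $\partial_2\eta_*$. The kernel is thus trivial
in our symmetry class. Since $K_*\eta_*$ is compact, the implicit function theorem
gives a solution $\tilde Y_\epsilon\in H^k$ for any fixed large $k$.

Each $\epsilon$-derivative of $\epsilon^2K_c$ is bounded by a polynomial in $|\xi|$.
Taking $k$ large therefore makes $\tilde Y_\epsilon\in H^4$ as many times
differentiable near $\epsilon=0$ as we wish. At fixed $\epsilon>0$, the implicit
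function theorem in the unscaled variables and elliptic regularity for $\psi$ give
smoothness in $c$ in every $H^k$.

Write $\eta_Q=-2\epsilon^2\tilde\eta$ and $\theta_Q=-\epsilon\tilde\theta$. By
uniqueness $\tilde\eta$ and $\tilde\theta$ are even in $\epsilon$. The first
stationary equation gives $\tilde\eta=c\,\partial_1\tilde\theta+\epsilon^2r$ with
$r=\eta_*^2+\partial_1^2\eta_*+O(\epsilon^2)$. With $\rho=1-2\epsilon^2\tilde\eta$,
\[
S=\frac{\epsilon^3}2\int\Big[(1-2\tilde\eta)(\partial_1\tilde\theta)^2+\rho(\partial_2\tilde\theta)^2
+\frac{(\partial_1\tilde\eta)^2+\epsilon^2(\partial_2\tilde\eta)^2}{\rho}+\epsilon^2r^2\Big]dX .
\]
The integral at $\epsilon=0$ equals $16\pi/9$ and is stationary at $\theta_*$. Its
$\epsilon^2$ coefficient is therefore
\[
\int\big[\eta_*^3-(\partial_1\eta_*)^2-\eta_*^4-(\partial_1^2\eta_*)^2+6\eta_*(\partial_1\eta_*)^2
+(\partial_2\eta_*)^2-2\eta_*(\partial_2\theta_*)^2\big].
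\]
In polar coordinates these are beta integrals, which give term by term
$\frac\pi{135}(240-240-224-480+768+48-32)=\frac{16\pi}{27}$. This proves
Eq.~(\ref{action}). As $P=-d(E-cP)/dc$, it follows that $P'<0$.

To prove Eq.~(\ref{coer}), use the norm
$\|g\|_0^2=2\int s_0=\int[(n-c\,\partial_1\varphi)^2+\epsilon^2(\partial_1\varphi)^2+(\partial_2\varphi)^2+\frac14|\nabla n|^2]$.
Since $\tilde Y_\epsilon=(\eta_*,\eta_*,0,0,0)+O(\epsilon)$ uniformly,
\[
S''(Q_c)[g,g]=\|g\|_0^2-6\int\eta_*(X)(\epsilon n)^2dx+O(\epsilon)\|g\|_0^2 .
\]
For the map $T:g\mapsto\epsilon n\in L^2$, the operator $TT^*$ is the multiplier
$\epsilon^2|k|^2/d$, which tends uniformly to $K_*$. The nonzero spectrum of
$6T^*\eta_*T$ thus tends to that of the compact operator
$6K_*^{1/2}\eta_*K_*^{1/2}$. By Ref.~\cite{LW}, the Hessian has one negative
eigenvalue and two eigenvalues near zero, and the rest of its spectrum is bounded
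below by a positive constant. The two small eigenvalues vanish by translation
invariance. By Eq.~(\ref{ker}), $S''[\partial_cQ_c,\partial_cQ_c]=P'<0$, and the
$S''$-orthogonal complement of $\partial_cQ_c$ is $\{P_1'(Q_c)g=0\}$. The Hessian is
coercive there modulo translations, which gives Eq.~(\ref{coer}).

(ii) The symbols $K_c$ and $\partial_cK_c$ satisfy the Mikhlin bounds of all orders.
So $K_c$ is bounded on $L^2$ with the $A_2$ weights $\min(1+|x|,R)$, uniformly in $R$.
Since $|\cN|\le C|Y|^2$ and $Y\to0$ at infinity, we get $|x|^{1/2}Y\in L^2$, and
$Y\in\cC_{1/4}$ by interpolation.

The $j$-th derivatives of the kernels are $O(|x|^{-2-j})$. Splitting the convolution
at $|x'|=|x|/2$ shows that both operators map $\cC_p$ into $\cC_{p'}$ for
$0<p'<p\le2$, and into $\cC_2$ for $p>2$. Iteration gives $Y\in\cC_2$ and
$\cN\in\cC_4$, and the same splitting gives $\nabla Y\in\cC_3$. Two iterations of the
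$c$-differentiated equation give $\partial_cY\in\cC_2$. The angular derivative is in
$\cC_2$ because $\nabla Y\in\cC_3$. All bounds are locally uniform in $c$.

Let $K^0$ be the part of $K_c$ that is homogeneous of degree zero at $k=0$. The kernel
of $K_c-K^0$ is $O(|x|^{-3})$, so $Y=K^0(x)\int\cN+O(|x|^{-3})$. The Green function of
$\epsilon^2\partial_1^2+\partial_2^2$ is $\log|w|/(2\pi\epsilon)$. This yields
Eq.~(\ref{far}) with $2\pi\epsilon D=c\int\cN_0-P$. Stationarity of $S$ under
dilations gives $\int\eta_Q^2=cP$, so $P>0$ and $\int\cN_0=-E+cP/2$. $\square$

\medskip
\textit{Interaction of distant dark lumps.--}
We show below that lumps centered at $q_1,\dots,q_N$ exchange momentum through their
dipole fields at the rates $F_j(q)$ given by
\begin{equation}\label{force}
F_{j,1}-\frac i\epsilon F_{j,2}=4\pi\epsilon D^2\,\Sigma_j(q),\qquad
\Sigma_j(q)=\sum_{k\ne j}w(q_j-q_k)^{-3}.
\end{equation}
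In terms of $w_j=w(q_j)$, the law $M\ddot q_j=F_j$ becomes
\begin{equation}\label{law}
\RE\ddot w_j=-\mu_\parallel\RE\Sigma_j,\quad \IM\ddot w_j=-\mu_\perp\IM\Sigma_j,\qquad
\mu_\parallel=\frac{4\pi\epsilon D^2}{|P'|},\quad \mu_\perp=\frac{4\pi c\,\epsilon^3D^2}{P}.
\end{equation}
For equal couplings this is the complex Calogero--Moser system known for KPI lumps
\cite{GPS}. We call distinct points $\zeta_1,\dots,\zeta_N\in\mathbb R^2$
\emph{balanced} if $q_j=\sqrt z\,\zeta_j$ solves Eq.~(\ref{law}). This means
$M\zeta_j/4+F_j(\zeta)=0$, or
\begin{equation}\label{bal}
\RE w(\zeta_j)=4\mu_\parallel\RE\Sigma_j(\zeta),\qquad \IM w(\zeta_j)=4\mu_\perp\IM\Sigma_j(\zeta).
\end{equation}

\smallskip\noindent
\textbf{Theorem.} \emph{Let $Q_c$ be a regular lump, for instance any of the shallow
lumps above. Let $N\ge2$, let $\zeta$ be balanced, and let $\delta>0$. Then
Eq.~(\ref{nls}) has a global finite-energy solution, without zeros for large $z$, such
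that as $z\to+\infty$
\begin{equation}\label{main}
\Big\|Y(U)-\sum_{j=1}^NY^{v_j}(\cdot-q_j)\Big\|=O(z^{-3/4+\delta}),\qquad
|q_j-\sqrt z\,\zeta_j|+z\Big|v_j-\frac{\zeta_j}{2\sqrt z}\Big|=O(z^{1/4+\delta})
\end{equation}
for suitable functions $q_j(z)$ and $v_j(z)$. Balanced configurations exist for every
$N$.}

\smallskip
The norm in Eq.~(\ref{main}) is the energy norm, so no energy is left in radiation.
The symmetry $\psi\mapsto\bar\psi(-x_1,x_2,-z)$ gives clusters that arrive from
$z=-\infty$.

The proof follows the scheme of backward construction and shooting \cite{CMM,MR}, with
an energy corrected by a virial term as in Refs.~\cite{RS,Jendrej}. The specific
difficulty is that the cluster, followed backward, contracts and compresses the sound
waves between the lumps. We need their norm to grow with an exponent below $3/4$, since
our expansion leaves errors of order $z^{-3/2}$ in the energy. The required margin
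comes from an elementary inequality. For $h=Y(g)$ put
\[
f(h)=n^2+\tfrac12|\nabla n|^2-cn\,\partial_1\varphi
+\tfrac{1+\epsilon}2\big(|\nabla\varphi|^2-n^2-\tfrac14|\nabla n|^2\big).
\]
Then
$3s_0-f=(1-\frac\epsilon2)|\nabla\varphi|^2+(1+\frac\epsilon2)n^2-2cn\,\partial_1\varphi+\frac\epsilon8|\nabla n|^2$
is positive definite, because $1-\epsilon^2/4>c^2$. Hence
\begin{equation}\label{key}
f\le4m_0s_0\qquad\text{for some }m_0\in(\tfrac23,\tfrac34).
\end{equation}
Fix $m\in(m_0,\frac34)$ and $\sigma\in(0,m-\frac12)$, each close to its upper limit.

\medskip
\textit{Construction of multi-pole dark lumps.--}
We choose a large integer $L$ and then a large $z_0$, and work on intervals
$[z_0,z_1]$. All estimates are uniform in $z_1$. Constants in $O(\cdot)$ and
$o(\cdot)$ may depend on $L$, but constants written $C$ do not. The notation
$O(z^{p+})$ means $O(z^{p'})$ for every $p'>p$.

\emph{Step 1: decomposition.} Take $0\le\chi\le1$, with $\sqrt\chi$ smooth, equal to
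$1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a small fixed $r_0$ and
$1\le\ell\le L$ set
\[
\chi_j=\chi\big(2^\ell|x/\sqrt z-\zeta_j|/r_0\big),\qquad
\chi_0=1-\chi\big(2^{-\ell}r_0|x|/\sqrt z\big),\qquad a=1-\sum_{j=0}^N\chi_j .
\]
Let $A_\ell$ be the union of the $N+1$ annuli on which these functions vary. The sets
$A_\ell$ are disjoint.

Put $Q_j=Q^{v_j}(\cdot-q_j)$, $Y_j=Y(Q_j)$, $Y_R=\sum Y_j$, and write $U=\sum Q_j+g$,
$h=Y(g)$. We solve Eq.~(\ref{nls}) backward from $z_1$, starting with $g=0$. For
$z<z_1$ the implicit function theorem defines $q_j$ and $v_j$ by
\begin{equation}\label{orth}
\int n\,\nabla\eta_Q(x-q_j)=0,\qquad \bP(v_j)-\int\chi_j\eta\nabla\theta=\text{const},
\end{equation}
where $\ell=1$ in the second condition. Define
\[
\Xi=z^\sigma\Big(\frac{q_j}{\sqrt z}-\zeta_j,\ \sqrt z\,[\bP(v_j)-\bP(0)]-\tfrac12M\zeta_j\Big)_{j\le N},
\qquad \mathsf A=\begin{pmatrix}-\frac12&M^{-1}\\ F'(\zeta)&\frac12\end{pmatrix}.
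\]
We may take $\sigma$ such that $\mathsf A+\sigma$ has no eigenvalue on the imaginary
axis. Let $\Xi_\pm$ be the corresponding spectral components, with Euclidean norms in
which $\pm(\mathsf A+\sigma)$ has a positive quadratic form. We follow the solution as
long as
\begin{equation}\label{boot}
\|h\|\le z^{-m},\qquad\|h\|_\infty\le\delta_0,\qquad\|\psi_z\|_{H^1}\le1,\qquad|\Xi_\pm|\le1 .
\end{equation}
Here $\delta_0$ is small enough to keep $|\psi|$ away from zero. Steps 2--7 improve the
first three bounds.

Introduce the relative energy density and the interaction
\[
e=s(Y_R+h)-s(Y_R)-\sum_js'(Y_j)\cdot h,\qquad \iota=s'(Y_R)-\sum_js'(Y_j).
\]
Since $|\iota|\le C\sum_{j\ne k}|Y_j||Y_k|$, we have $\iota=O(z^{-1})$ in every
Sobolev norm. Let
\[
W=U_z+\sum_jv_j\cdot\nabla Q_j,\qquad B=\sum_jB_j,\quad
B_j=(v_j-\dot q_j)\cdot\nabla Q_j+\dot v_j\cdot\partial_vQ_j .
\]
Then Eqs.~(\ref{ham}) and (\ref{ker}) give the exact equations
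\begin{equation}\label{geq}
\dot g=W-B,\qquad \Omega(W,V)=\Lambda(V):=\int\partial_he\cdot Y(V).
\end{equation}

\emph{Step 2: the force.} By Eqs.~(\ref{ham}) and (\ref{Cb}),
\[
\tfrac d{dz}P_b(U)=P_{\dot b}(U)+\int\big[s'(Y)\cdot C_bY-s(Y)\dv b\big].
\]
Take for $b$ the product of $\chi_j$ and a constant vector. The integrals are then over
an annulus of radius comparable to $\sqrt z$. There, by Eq.~(\ref{far}), $Y(U)$ equals
$(c\,\partial_1\vartheta,\nabla\vartheta,0)$ up to $O(z^{-m})$ in $L^2$, where now
$\vartheta=\RE\Psi(w)$ and $\Psi=D\sum_k(w-w_k)^{-1}$. This field has $L^2$ norm
$O(z^{-1/2})$ on the annulus, and $\nabla b=O(z^{-1/2})$. Substituting it and replacing
$s$ by $s_0$ therefore costs $O(z^{-1-m})$, while $P_{\dot b}(U)=O(z^{-2})$.

In the coordinates $(x_1,\epsilon x_2)$, what remains is the flux of the stress tensor
of the harmonic function $\vartheta$. The Blasius formula gives
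\[
F_{j,1}-\frac i\epsilon F_{j,2}=-\frac\epsilon{2i}\oint_{w_j}\Psi'(w)^2dw=4\pi\epsilon D^2\Sigma_j ,
\]
which is Eq.~(\ref{force}). We obtain
\begin{equation}\label{mod}
\tfrac d{dz}\bP(v_j)=F_j(q)+O(z^{-1-m}),\qquad \dot q_j-v_j=O(z^{-m}),\qquad
\bP'(Q_j)g=O(z^{-1+}).
\end{equation}
In particular $\dot v_j=O(z^{-3/2})$. The second estimate follows by differentiating
the first condition in Eq.~(\ref{orth}) and using Eq.~(\ref{geq}). The third follows
from the expansion $\int\chi_j\eta\nabla\theta=\bP(v_j)+\bP'(Q_j)g+O(z^{-1+})$, applied
at $z$ and at $z_1$.

\emph{Step 3: no zeros form.} Equation (\ref{geq}) gives $W=O(z^{-m})$ in $H^{-1}$.
Thus $\psi_z$ is the sum of a term $O(z^{-1/2})$ in $H^1$ and a term that is
$O(z^{-m})$ in $H^{-1}$ and bounded in $H^1$. By interpolation,
$\|\psi_z\|=O(z^{-m/2})$. Differentiating Eq.~(\ref{nls}) gives
\[
\frac d{dz}\int\Big[\tfrac12|\nabla\psi_z|^2+c\RE(i\bar\psi_z\partial_1\psi_z)+\eta|\psi_z|^2+\tfrac12\eta_z^2\Big]
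=3\int\eta_z|\psi_z|^2 .
\]
The function $\psi_z$ solves a linear Schr\"odinger equation with bounded potentials.
By the $L^4$ Strichartz estimate, the integral of $\|\psi_z\|_{L^3}^3$ over a unit
interval is at most $C\sup\|\psi_z\|^3=O(z^{-3m/2})$. This is summable because
$m>2/3$. At $z_1$ we have $\|\psi_z\|_{H^1}=O(z_1^{-1/2})$, so
$\|\psi_z\|_{H^1}=o(1)$ throughout. Equation (\ref{nls}) now bounds $\nabla\psi$, and
hence $h$, in $H^2$. Interpolation gives $\|h\|_\infty=O(z^{-m/2})$.

\emph{Step 4: energy in the expanding frame.} For each $\ell$ let
\[
b=\sum_{j=1}^N\chi_jv_j+\frac{a\,x}{2z},\qquad \mathcal F=\int e-P_b(g).
\]
Then $b=O(z^{-1/2})$, $|\dot b|+|\nabla^2b|=O(z^{-3/2})$, and
\begin{equation}\label{gradb}
\Big|\nabla b-\frac a{2z}\,{\rm Id}\Big|\le\frac Cz\,\mathbf 1_{A_\ell}.
\end{equation}
We denote by $\mathcal R_\ell$ any quantity bounded in absolute value by
$Cz^{-m}\|h\|_{L^2(A_\ell)}+o(z^{-2m})$.

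Let $G_j=\partial e/\partial Y_j=s'(Y_R+h)-s'(Y_R)-s''(Y_j)h$. Since
$\Lambda(W)=\Omega(W,W)=0$, Eqs.~(\ref{ham}), (\ref{Cb}) and (\ref{geq}) give
\begin{align*}
\tfrac d{dz}\textstyle\int e&=\textstyle\sum_j\int G_j\cdot\dot Y_j-\Lambda(B),\\
\tfrac d{dz}P_b(g)&=P_{\dot b}(g)+\Lambda(X_bg)-P_b''[g,B],\\
\Lambda(X_bg)&=\textstyle\int(\partial_he\cdot C_bh-e\dv b)-\sum_j\int G_j\cdot(b\cdot\nabla Y_j).
\end{align*}
Insert $\dot Y_j=Y(B_j)-v_j\cdot\nabla Y_j$ and $G_j-\partial_he=-s''(Y_j)h-\iota$.
This yields the identity
\begin{align}
\dot{\mathcal F}={}&-\int(\partial_he\cdot C_bh-e\dv b)-\int\iota\cdot Y(B)\nonumber\\
&-\sum_j(S''(Q_j)-P_b'')[g,B_j]+\sum_j\int G_j\cdot\big((b-v_j)\cdot\nabla Y_j\big)-P_{\dot b}(g).\label{ident}
\end{align}

The second line is $O(z^{-5/2+})$, because $b=v_j$ on a disc of radius comparable to
$\sqrt z$ around $q_j$. Indeed, by Eq.~(\ref{ker}),
\[
(S''(Q_j)-P_b'')[g,B_j]=\dot v_j\cdot\bP'(Q_j)g-P_{b-v_j}''[g,B_j]=O(z^{-5/2+})+O(z^{-3/2-2m}).
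\]
Next, $(b-v_j)\cdot\nabla Y_j=O(z^{-2})$ uniformly and $\int|G_j|=O(\|h\|)$. Finally,
$P_{\dot b}(g)=O(z^{-3/2-2m})$.

The first integral in Eq.~(\ref{ident}) is supported where $Y_R=O(z^{-1})$. By Step 3
we may replace $e$ by $s_0(h)$ there, with an error $o(z^{-1-2m})$. For $b=x$ one has
$C_bh=(2n,\nabla\varphi,3\nabla n)$. Using Eq.~(\ref{gradb}) and $m<3/4$, we arrive at
\begin{equation}\label{Fdot}
\dot{\mathcal F}=-\frac1{2z}\int a\big(n^2+\tfrac12|\nabla n|^2-cn\,\partial_1\varphi\big)
-\sum_j(v_j-\dot q_j)\cdot\Phi_j+\frac{\mathcal R_\ell}z,\qquad \Phi_j=\int\iota\cdot\nabla Y_j .
\end{equation}

\emph{Step 5: removing the drift term.} We first show that $\Phi_j=O(z^{-3/2})$ and
$\dot\Phi_j=O(z^{-2})$. Put $\bar Y=Y_R-Y_j$ and
$e_*=s(Y_j+\bar Y)-s(Y_j)-s(\bar Y)-s'(\bar Y)\cdot Y_j$. Replacing $\iota$ by
$\partial e_*/\partial Y_j$ changes $\Phi_j$ by $O(z^{-2})$. Since $\int\nabla e_*=0$
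and $|\partial e_*/\partial\bar Y|\le C|Y_j|^2$, we get
\[
|\Phi_j|\le C\int|Y_j|^2|\nabla\bar Y|+O(z^{-2})=O(z^{-3/2}).
\]
For $k\ne j$, $|\partial_{q_k}\Phi_j|\le C\int|\nabla Y_k||\nabla Y_j|=O(z^{-3/2})$.
Translation invariance gives the same bound for $k=j$, and
$\partial_v\Phi_j=O(z^{-1})$. The bound on $\dot\Phi_j$ follows.

The phase of $\partial_vQ^v$ is not square integrable, so we filter out its longest
waves. Set
\[
Z_j=(1-e^{z^2\Delta})\,\partial_vQ^v|_{v=0}(\cdot-q_j),\qquad J_j=\Omega(g,Z_j).
\]
Here $-\int\varphi\,\eta_Z$ is understood as
$\int\nabla\varphi\cdot\nabla\Delta^{-1}\eta_Z$. As $\partial_vY^v\in L^p$ for all
$p>1$, the Hausdorff--Young inequality shows that the filter changes
$Y(\partial_vQ^v)$ by $O(z^{-1+})$ in $L^2$. It also gives
$|\Omega(V,Z_j)|\le O(z^{0+})\|Y(V)\|$ and $\Omega(g,\dot Z_j)=O(z^{-1/2-m})$. By
Eqs.~(\ref{ham}), (\ref{ker}) and (\ref{mod}),
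\[
\Lambda(Z_j)=\bP'(Q_j)g+O(z^{-1})=O(z^{-1+}),\qquad
\Omega(Z_j,B)=M(v_j-\dot q_j)+O(z^{-1/2-m}).
\]
Hence $\dot J_j=M(v_j-\dot q_j)+O(z^{-1+})$ and $J_j=O(z^{-m+})$. The correction
$\mathcal J=\sum_j\Phi_j\cdot M^{-1}J_j$ therefore satisfies
\begin{equation}\label{Jdot}
\mathcal J=o(z^{-2m}),\qquad \dot{\mathcal J}=\sum_j(v_j-\dot q_j)\cdot\Phi_j+O(z^{-5/2+}).
\end{equation}

\emph{Step 6: equipartition.} The energy controls $\nabla\varphi$ but not $\varphi$,
so we flatten the phase instead of cutting it off. Let $\bar\varphi_j$ be its mean on
the $j$-th annulus, taken with a fixed smooth weight scaled to that annulus. Put
\[
\Theta\varphi=a\varphi+\sum_{j=0}^N\chi_j\bar\varphi_j-\bar\varphi_0,\qquad
\mathcal G=\int n\,\Theta\varphi .
\]
The function $\Theta\varphi$ has compact support, and
$\nabla\Theta\varphi=a\nabla\varphi-\sum_j(\varphi-\bar\varphi_j)\nabla\chi_j$.
Poincar\'e's inequality gives $\|\Theta\varphi\|=O(z^{1/2-m})$ and
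$\|\dot\Theta\varphi\|=O(z^{-1/2-m})$. The difference $\Theta^*n-an$ is a combination
of the weights, with norm at most $C\|n\|$. So, for $V=(-\Theta^*n,\Theta\varphi)$, the
field $Y(V)$ equals $a(-n,\nabla\varphi,-\nabla n)$ plus a term supported in $A_\ell$
with norm at most $C\|h\|$.

By Eq.~(\ref{geq}),
$\dot{\mathcal G}=\Lambda(V)-\Omega(B,V)+\int n\,\dot\Theta\varphi$. Since $Y(V)$
vanishes near the lumps, $\Omega(V,\nabla Q_j)=\bP'(Q_j)V=O(z^{-1/2-m})$. The terms of
$\Omega(B,V)$ that contain $\dot v_j$ are $O(z^{-1-m})$. Thus
\begin{equation}\label{Gdot}
\mathcal G=O(z^{1/2-2m}),\qquad
\dot{\mathcal G}=\int a\big(|\nabla\varphi|^2-n^2-\tfrac14|\nabla n|^2\big)+\mathcal R_\ell .
\end{equation}
Set $\mathcal H_\ell=\mathcal F+\mathcal J-(1+\epsilon)\mathcal G/(4z)$. Equations
(\ref{Fdot})--(\ref{Gdot}) and (\ref{key}) give
\begin{equation}\label{Hdot}
\dot{\mathcal H}_\ell=-\frac1{2z}\int af(h)+\frac{\mathcal R_\ell}z
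\ge-\frac{2m_0}z\int as_0(h)+\frac{\mathcal R_\ell}z .
\end{equation}

\emph{Step 7: closing the estimate.} We have
$\mathcal H_\ell=\frac12\int s''(Y_R)[h,h]+o(z^{-2m})$. Split this integral with the
partition $a,\chi_0,\dots,\chi_N$. For $j\ge1$ apply Eq.~(\ref{coer}), centered at
$q_j$, to $g_j=\sqrt{\chi_j}\,(n,\varphi-\bar\varphi_j)$. By Poincar\'e's inequality,
$\|Y(g_j)-\sqrt{\chi_j}\,h\|\le C\|h\|_{L^2(A_\ell)}$. The two subtracted terms in
Eq.~(\ref{coer}) are $o(z^{-2m})$ by Eqs.~(\ref{orth}) and (\ref{mod}). Therefore
\begin{equation}\label{Hlow}
\mathcal H_\ell\ge\int(a+\chi_0)s_0(h)+\frac\lambda2\sum_{j=1}^N\int\chi_j|h|^2+\mathcal R_\ell .
\end{equation}

Let $\mathcal H$ be the average of $\mathcal H_\ell$ over $\ell$. The sets $A_\ell$
are disjoint, so for large $z_0$ the average of $|\mathcal R_\ell|$ is at most
$CL^{-1/2}z^{-2m}$. Equations (\ref{Hdot}) and (\ref{Hlow}) then give
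\[
\frac d{dz}\big(z^{2m_0}\mathcal H\big)\ge-CL^{-1/2}z^{2m_0-2m-1},\qquad
\|h\|^2\le C\mathcal H+CL^{-1/2}z^{-2m}.
\]
Integrate from $z$ to $z_1$, where $\mathcal H=0$. Since $m>m_0$, we find
$\|h\|^2\le CL^{-1/2}z^{-2m}$. For large $L$ this improves the first bound in
Eq.~(\ref{boot}).

\emph{Step 8: shooting and passage to the limit.} By Eq.~(\ref{mod}) and the balance
condition,
\[
z\dot\Xi=(\mathsf A+\sigma)\Xi+O(z^{-\sigma}+z^{\sigma+1/2-m})=(\mathsf A+\sigma)\Xi+o(1).
\]
Take $\Xi_+(z_1)=0$ and let $\Xi_-(z_1)$ range over the closed unit ball. As $z$
decreases, $|\Xi_+|$ cannot reach $1$, and $\Xi_-$ can reach the unit sphere only by
crossing it transversally outward. If every choice violated Eq.~(\ref{boot}) before
$z_0$, the exit point would define a continuous retraction of the ball onto its
boundary. Hence some choice satisfies Eq.~(\ref{boot}) on all of $[z_0,z_1]$.

Now let $z_1\to\infty$. By Step 3 and Eq.~(\ref{mod}), a subsequence of the solutions
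and their parameters converges locally uniformly. The limit solves Eq.~(\ref{nls}) on
$[z_0,\infty)$ and obeys Eq.~(\ref{boot}), which implies Eq.~(\ref{main}). It extends
to all $z$ by Ref.~\cite{Gerard}. It remains to exhibit balanced configurations.

\medskip
\textit{Patterns and anomalous scattering.--}
Let $\omega_1,\dots,\omega_N$ be the zeros of a Wronskian of Hermite polynomials, and
assume that they are simple. Then
\begin{equation}\label{locus}
\omega_j=2\sum_{k\ne j}(\omega_j-\omega_k)^{-3},
\end{equation}
and the Jacobian of this system is invertible, its eigenvalues being squares of
positive integers \cite{FV}. For the real zeros of $H_N$ itself, both
\begin{equation}\label{herm}
\zeta_j=(2\mu_\parallel)^{1/4}(\omega_j,0)\qquad\text{and}\qquad
\zeta_j=\epsilon^{-1}(2\mu_\perp)^{1/4}(0,\omega_j)
\end{equation}
solve Eq.~(\ref{bal}). Every regular lump thus forms a temporal train and a spatial row
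of any length. This completes the proof of the theorem. $\square$

For shallow lumps, Eq.~(\ref{action}) gives
$P=\frac{8\pi}3\epsilon\,(1+\epsilon^2/18+O(\epsilon^4))$ and
$D=-2+\epsilon^2/9+O(\epsilon^4)$. Hence
\begin{equation}\label{split}
\mu_\parallel=6\epsilon^2\big(1+\tfrac29\epsilon^2+O(\epsilon^4)\big),\qquad
\mu_\perp=6\epsilon^2\big(1-\tfrac23\epsilon^2+O(\epsilon^4)\big).
\end{equation}
In the unknowns $w(\zeta_j)/(2\mu_\parallel)^{1/4}$, Eq.~(\ref{bal}) is an
$O(\epsilon^2)$ perturbation of Eq.~(\ref{locus}). By the implicit function theorem,
each Wronskian with simple zeros gives a balanced configuration for small $\epsilon$,
and so an exact NLSE solution. For example, the Wronskian $32\omega^4+24$ of $H_2$ and
$H_3$ gives four lumps at the corners of an expanding rectangle.

The splitting in Eq.~(\ref{split}) has a qualitative effect. In KPI a pair can arrive
along the $t$ axis and leave along the $y$ axis, with the square-root law at both ends.
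To test this in Eq.~(\ref{law}), put $w=w_1-w_2$ and
\[
I=\frac{(\RE w)^2}{\mu_\parallel}-\frac{(\IM w)^2}{\mu_\perp},\qquad
\mathcal E=\frac{(\RE\dot w)^2}{2\mu_\parallel}-\frac{(\IM\dot w)^2}{2\mu_\perp}-\RE\frac1{w^2}.
\]
Differentiation gives $\dot{\mathcal E}=0$ and $\ddot I=4\mathcal E$. An orbit of the
KPI type has $\mathcal E=0$, so $I$ is linear in $z$. By Eq.~(\ref{herm}), its slope
must be $-\sqrt{8/\mu_\parallel}$ on arrival and $-\sqrt{8/\mu_\perp}$ on departure.
For small $\epsilon>0$ these values differ, so the pair law has no such orbit. This
conclusion concerns Eq.~(\ref{law}); we have not proved the corresponding exclusion for
the NLSE.

\medskip
\textit{Experiments in optics.--}
Jones--Roberts solitons have been observed in a paraxial fluid of light \cite{Baker},
which makes that system a natural candidate. In the variables of Eq.~(\ref{phys}), the
two exact pairs separate as
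\[
\Delta t\sim(8\mu_\parallel)^{1/4}\sqrt{\alpha z},\qquad
\Delta y\sim\epsilon^{-1}(8\mu_\perp)^{1/4}\sqrt{\beta z}.
\]
The Kerr coefficient and the background intensity drop out, leaving only the relative
depth of the lumps. The ratio of the two rates measures
$\mu_\parallel/\mu_\perp=1+\frac89\epsilon^2+O(\epsilon^4)$, whose departure from $1$
is about one third of the relative depth. The input has to be tuned, and we make no
stability claim for the clusters.

\medskip
\textit{Conclusions.--}
Multi-pole dark lumps exist as exact solutions of the (2+1)D NLSE, with any number of
dips and over infinite propagation distance. The result is unconditional for shallow
lumps, although the depth threshold is not explicit. It also holds for every deeper
lump that is regular. The separation rates are exact at finite depth and reveal an
anisotropy that KPI theory does not contain. Each solution is described at one end of
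the $z$ axis, and following it through the collision region remains open.

\end{document}
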